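\documentclass[11pt]{article}
\usepackage{amsthm,amssymb,amsmath}
\usepackage{enumerate}
\usepackage[T1]{fontenc}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand\abs[1]{\lvert #1\rvert}
\newcommand\F{\mathbb F}
\newcommand\PP{\mathcal P}
\newcommand\rank{\operatorname{rank}}

\begin{document}
\title{Rank-width and linear rank-width in linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By Bodlaender's theorem, a tree-decomposition of width at most $k$ can be found in linear time for each fixed $k$. For rank-width, a long series of improvements has led to the running time $O_k(n^{1+o(1)})+O(m)$ on graphs with $n$ vertices and $m$ edges [T.~Korhonen and M.~Soko\l owski (2024)], but linear time has not been reached.

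We give a deterministic algorithm that, in time $O_k(n+m)$, finds a rank-decomposition of width at most $k$ or reports that there is none. The same holds for linear rank-width. Consequently, every monadic second-order property with quantification over vertex sets can be tested in linear time on graphs of bounded clique-width, with no decomposition supplied. We also obtain linear-time algorithms for branch-width at most $k$ and path-width at most $k$ of matroids given by the nonzero entries of a standard representation over a fixed finite field.
\end{abstract}

\section{Introduction}

The \emph{cut-rank} of a set $X$ of vertices of a graph $G$ is the rank, over the binary field, of the adjacency matrix between $X$ and $V(G)-X$. A \emph{rank-decomposition} splits $V(G)$ into two sets recursively until only single vertices remain, and its \emph{width} is the largest cut-rank of a set that occurs. The least possible width is the \emph{rank-width} of $G$. A \emph{linear layout} is an ordering of $V(G)$, its width is the largest cut-rank of an initial segment, and the least possible width is the \emph{linear rank-width} of $G$.

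Two theorems together give linear-time algorithms on graphs of bounded tree-width. Courcelle~\cite{Courcelle1990} showed how to test a monadic second-order property in linear time once a tree-decomposition is given, and Bodlaender~\cite{Bodlaender1996} showed how to find the decomposition in linear time. Courcelle, Makowsky, and Rotics~\cite{CMR2000} proved the analog of the first theorem for clique-width, which is bounded on the same classes as rank-width~\cite{OS2006}. Our goal is the analog of the second.

Let $n$ and $m$ be the numbers of vertices and edges, and let $O_k$ hide a factor depending on $k$. Oum and Seymour~\cite{OS2006} introduced rank-width together with an approximation algorithm running in time $O_k(n^9\log n)$, and Oum~\cite{Oum2008a} reduced the time to $O_k(n^3)$. Courcelle and Oum~\cite{CO2007} showed how to pass from an approximation to the exact value. Hlin\v{e}n\'y and Oum~\cite{HO2008} found optimal decompositions in cubic time, and Jeong, Kim, and Oum~\cite{JKO2017,JKO2021} did so by dynamic programming for both linear rank-width and rank-width. Fomin and Korhonen~\cite{FK2024} reached quadratic time. The best bound for rank-width so far is $O_k(n^{1+o(1)})+O(m)$, which Korhonen and Soko\l owski~\cite{KS2024} obtained from a data structure for dynamic graphs. For rank-width at most~$1$, linear time follows from the split decomposition algorithm of Dahlhaus~\cite{Dahlhaus2000}. To our knowledge, the existence of a linear-time algorithm was open for every $k\ge2$. Our main theorem settles it.

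\begin{theorem}\label{thm:main}
There is a deterministic algorithm that, given an integer $k$ and a graph with $n$ vertices and $m$ edges, in time $O_k(n+m)$ finds a rank-decomposition of width at most~$k$ or correctly reports that there is none. The same holds for linear layouts of width at most~$k$.
\end{theorem}

The hidden factor is computable but very large. Unlike the factor in~\cite{KS2024}, it multiplies $m$ as well as $n$. For fixed $k$, the running time is optimal, and it lets us drop the assumption in~\cite{CMR2000} that a decomposition comes with the input.

\begin{corollary}\label{cor:mso}
Let $k$ be an integer and let $\varphi$ be a counting monadic second-order sentence that quantifies over vertices and sets of vertices. Given the adjacency lists of a graph of clique-width at most $k$, one can decide in time $O_{k,\varphi}(n+m)$ whether it satisfies~$\varphi$.
\end{corollary}

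Our proof works over every finite field, and so it applies to matroids as well. Korhonen and Oum~\cite{KO2026} recently showed that branch-width is fixed-parameter tractable for all connectivity functions. For matroids given by a standard representation over a finite field $\F$, Choi, Korhonen, and Oum~\cite{CKO2026} handle branch-width and path-width in time $O_{k,\F}(n^2)$. We replace $n^2$ by the size of the sparse input.

\begin{theorem}\label{thm:matroid}
Let $\F$ be a finite field. Given an integer $k$ and the $m$ nonzero entries of a standard representation of an $n$-element matroid over $\F$, one can in time $O_{k,\F}(n+m)$ find a branch-decomposition of width at most $k$ or correctly report that there is none. The same holds for path-decompositions.
\end{theorem}

Our starting point is the argument by which Kant\'e, Kim, Kwon, and Oum~\cite{KKKO2023} bound the size of obstructions for linear rank-width. A long chain of small cuts contains many cuts of equal value with no smaller cut between them. One side of a small cut matters only through a finite summary, its \emph{full set}. So some stretch between two repeated cuts makes no difference, and linkedness guarantees that it can be removed safely. In short, a large graph of small width always has a place where it can be shrunk.

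We use this idea twice. First, we move the stretch between two repeated cuts instead of removing it. This shows that some optimal decomposition breaks each set of a given approximate decomposition into boundedly many pieces. Full sets then turn an approximate decomposition into an optimal one in linear time.

Second, we find the approximate decomposition by shrinking the graph at linearly many places at once, as the reduction algorithms for tree-width do~\cite{ACPS1993,Bodlaender1996}. We keep a partition of the vertex set, remember only a few vertices of each part, and merge small groups of parts whose union has small cut-rank. The role of linkedness is played by the \emph{titanic} sets of Robertson and Seymour~\cite{RS1991} and Hlin\v{e}n\'y and Oum~\cite{HO2008}. Hierarchies of well-linked sets serve a similar purpose in Korhonen's work on dynamic tree-width~\cite{Korhonen2025}.

Two difficulties arise that have no counterpart for tree-width, and their solutions are the main new ingredients. One is that, in a dense graph, adjacency gives no hint of which parts belong together. We show that a single greedy pass writes the adjacency matrix as a sparse matrix plus a matrix that has small rank on most of the groups we seek. After that, local search finds enough groups. The other is that the number of edges need not decrease from one round to the next. We therefore ignore, in each round, a small fraction of the parts having the longest adjacency lists. The cost of reading the remaining lists adds up to $O_k(n+m)$ over all rounds.

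Section~\ref{sec:prelim} collects definitions and the facts on titanic sets that we need. Section~\ref{sec:repeated} rearranges a decomposition along repeated cuts, and Section~\ref{sec:full} uses full sets to compute an optimal decomposition from an approximate one. Section~\ref{sec:many} shows how to find many small cuts quickly. We prove Theorem~\ref{thm:main} in Section~\ref{sec:proof} and derive the other results in Section~\ref{sec:more}.

\section{Preliminaries}\label{sec:prelim}

We fix a finite field $\F$ with $q$ elements and an integer $k\ge1$. From now on, $O(\cdot)$ may hide a computable factor depending on $k$ and $q$. Algorithms run on a random access machine with words of logarithmic length.

\subsection{Cut-rank and bases}

Let $A$ be a symmetric $V\times V$ matrix over $\F$, where $n=\abs V\ge2$. Each row is given as the list of its nonzero entries. We write $d(v)$ for the length of the list of $v$, and $m=\sum_v d(v)$. The \emph{cut-rank} of $X\subseteq V$ is
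\[ \rho(X)=\rank A[X,V-X]. \]
This function satisfies $\rho(X)=\rho(V-X)$ and is submodular, see~\cite{OS2006}. Hence, for all $X,Y\subseteq V$,
\begin{align}
\rho(X)+\rho(Y)&\ge\rho(X\cap Y)+\rho(X\cup Y),\label{eq:sub}\\
\rho(X)+\rho(Y)&\ge\rho(X-Y)+\rho(Y-X).\label{eq:posi}
\end{align}

A \emph{basis} of $X$ is a subset of $X$ that indexes a basis of the row space of $A[X,V-X]$. As $A$ is symmetric, it also indexes a basis of the column space of $A[V-X,X]$.

\begin{lemma}\label{lem:basis}
Let $\PP$ be a partition of $V$, let $R$ be the union of one basis of each part, and let $X$ be a union of parts. Then the rows of $A[R\cap X,V-X]$ span the row space of $A[X,V-X]$, and they satisfy the same linear relations as the rows of $A[R\cap X,R-X]$. In particular, $\rho(X)=\rank A[R\cap X,R-X]$.
\end{lemma}
\begin{proof}
In $A[X,V-X]$, the rows of a part inside $X$ are spanned by the rows of its basis, and the columns of a part outside $X$ are spanned by the columns of its basis.
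\end{proof}

\subsection{Decompositions}

A \emph{decomposition} is a rooted tree with leaf set $V$ in which every other node has exactly two children. The set of leaves below a node is a \emph{cluster}, and we identify a node with its cluster. The \emph{width} is the largest cut-rank of a cluster, and the \emph{branch-width} of $\rho$ is the least width of a decomposition. Suppressing the root gives the usual unrooted form, in which all internal nodes have degree $3$ and each edge divides $V$ into two \emph{sides}.

A decomposition is \emph{linear} if every internal node has a leaf as a child. Its clusters are then the singletons and the initial segments of an ordering of $V$. Since singletons have cut-rank at most $1\le k$, linear decompositions of width at most $k$ correspond to linear layouts of width at most $k$.

An \emph{annotated} decomposition has an ordered basis $R_X$ for each cluster $X$. If $X$ has children $X_1$ and $X_2$, then we require $R_X\subseteq R_{X_1}\cup R_{X_2}$, and two matrices are stored at~$X$. One is $A[R_{X_1},R_{X_2}]$. The other expresses the rows of $A[R_{X_1}\cup R_{X_2},V-X]$ in the basis~$R_X$. For $v\in X$, the \emph{label} $c_X(v)$ is the coordinate vector of the row $A[\{v\},V-X]$ in this basis. We have
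\begin{equation}\label{eq:label}
A_{uv}=c_{X_1}(u)^{\mathsf T}\,A[R_{X_1},R_{X_2}]\,c_{X_2}(v)\qquad\text{for }u\in X_1,\ v\in X_2,
\end{equation}
and the second stored matrix determines $c_X(v)$ from $c_{X_i}(v)$ for $v\in X_i$.

\subsection{Titanic sets}

Let $P$ be a nonempty subset of $V$. A set $Y\subseteq V$ is \emph{$P$-light} if $\rho(Y\cap P)<\rho(P)$, and \emph{$P$-heavy} otherwise. The set $P$ is \emph{titanic} if it is not the union of three disjoint, possibly empty, $P$-light sets. Singletons and sets of cut-rank $0$ are titanic. A partition of $V$ is \emph{titanic} if all its parts are. The lemmas of this subsection are variants of results in \cite{RS1991,HO2008,Korhonen2025}. We prove them in the form that we need.

\begin{lemma}\label{lem:heavy}
Let $P$ be titanic.
\begin{enumerate}[(i)]
\item If $Y$ is $P$-heavy, then $\rho(Y\cup P)\le\rho(Y)$. If $V-Y$ is $P$-heavy, then $\rho(Y-P)\le\rho(Y)$.
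\item No two $P$-light sets cover $P$.
\end{enumerate}
\end{lemma}
\begin{proof}
Statement (i) follows from \eqref{eq:sub} and symmetry. For (ii), suppose that $Y$ and $Y'$ are $P$-light subsets of $P$ with union $P$. Then $\rho(P)>0$, and so $\emptyset$ is $P$-light. By \eqref{eq:posi}, we may assume that $Y-Y'$ is $P$-light. The sets $Y-Y'$, $Y'$, $\emptyset$ show that $P$ is not titanic.
\end{proof}

\begin{lemma}\label{lem:split}
Let $\PP$ be a titanic partition and let $X$ be a nonempty union of parts. Then $X$ can be partitioned into at most $3^{\rho(X)}$ titanic sets, each a union of parts. Such a partition can be computed from the cut-ranks of the unions of parts inside $X$.
\end{lemma}
\begin{proof}
We claim that if $X$ is not titanic, then it is the disjoint union of three unions of parts, each of cut-rank less than $\rho(X)$. The lemma follows by searching for such a triple and recursing on its nonempty members.

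Write $X$ as the disjoint union of sets $X_1,X_2,X_3$ of cut-rank less than $\rho(X)$, so that as few parts as possible meet two or more of them. Suppose that $P$ is such a part. There is an index $i$ such that $X_i$ and both sets $V-X_j$ with $j\ne i$ are $P$-heavy. Indeed, if some $V-X_i$ is $P$-light, then this $i$ works by Lemma~\ref{lem:heavy}(ii). Otherwise we take any $i$ for which $X_i$ is $P$-heavy. By Lemma~\ref{lem:heavy}(i), moving all of $P$ into $X_i$ increases none of the three cut-ranks. This contradicts our choice.
\end{proof}

\begin{lemma}\label{lem:tree}
Suppose that $\rho$ has branch-width at most $k$, and let $\PP$ be a titanic partition. Then the parts can be placed at distinct leaves of a tree of maximum degree at most $3$ so that, for every edge, the union of the parts on either side has cut-rank at most $2k$. In particular, every part has cut-rank at most $2k$.
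\end{lemma}
\begin{proof}
Let $T$ be an unrooted decomposition of width at most $k$, with its edges viewed as line segments. For each part $P$ we find a point $x_P$, either a leaf or an interior point of an edge, with the following property.
\begin{quote}
$(*)$ If $Y$ is a side of an edge $e$, and $x_P$ lies in the interior of $e$ or on the same side of $e$ as $Y$, then $Y$ is $P$-heavy.
\end{quote}
If no side is $P$-light, then any interior point will do. Otherwise let $Y$ be a maximal $P$-light side, and let $w$ be the end of its edge that is away from $Y$. For every edge of $T$, the side on which $w$ lies either properly contains $Y$ or contains $V-Y$. It is therefore $P$-heavy, by maximality or by Lemma~\ref{lem:heavy}(ii). If $w$ is a leaf, then let $x_P=w$; in this case $w\in P$, because $\{w\}$ is $P$-heavy and $\rho(P)>0$. If $w$ is not a leaf, then one of the three branches at $w$ is $P$-heavy, and we choose $x_P$ in the interior of the edge from $w$ into that branch. This proves $(*)$, and we may take the points $x_P$ to be distinct.

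If $x_P$ is a leaf, then we place $P$ there. Otherwise we subdivide $T$ at $x_P$ and place $P$ at a new leaf adjacent to $x_P$. Consider an edge of the new tree that is a segment of an edge $e$ of $T$. Let $Y$ be a side of $e$, and let $Y^*$ be the union of the parts placed on the corresponding side of the segment. By $(*)$, the set $Y$ is $P$-heavy for each part $P\subseteq Y^*$, and $V-Y$ is $P$-heavy for each other part $P$. We turn $Y$ into $Y^*$ by adding or removing one part at a time. A step does not change the intersection with any other part, and so Lemma~\ref{lem:heavy}(i) gives $\rho(Y^*)\le\rho(Y)\le k$. A part at a new leaf is the difference of two such sets $Y^*$, and so it has cut-rank at most $2k$ by \eqref{eq:posi}.
\end{proof}

\section{Rearranging along repeated cuts}\label{sec:repeated}

We need the following simple form of \cite[Lemma~4.1]{KKKO2023}, in which consecutive terms may differ arbitrarily.

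\begin{lemma}\label{lem:repeat}
Let $h\ge1$. If a sequence $a_1,a_2,\ldots$ of at least $3^h$ integers takes at most $h$ values, then there are $i$ and $j\ge i+2$ such that $a_i=a_j\le a_x$ for all $i\le x\le j$.
\end{lemma}
\begin{proof}
If the minimum occurs three times, as it does when $h=1$, then we take its first and last occurrences. Otherwise some $3^{h-1}$ consecutive terms avoid the minimum, and we apply induction to them.
\end{proof}

A \emph{piece} of a decomposition is a set $S-S'$, where $S$ is a cluster and $S'\subsetneq S$ is a cluster or is empty. For an integer $\theta\ge1$, let
\[ p(\theta)=(4\theta+1)(2\theta+2)(3^{k+1}+2). \]

\begin{lemma}\label{lem:local}
Let $T$ be a decomposition of width at most $k$, and let $X\subseteq V$ satisfy $\rho(X)\le\theta$. Then there is a decomposition $T'$ of width at most $k$ such that
\begin{enumerate}[(i)]
\item $X$ is the disjoint union of at most $p(\theta)$ pieces of $T'$,
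\item every piece of $T$ contained in $X$ or in $V-X$ is a piece of $T'$, and
\item if $T$ is linear, then so is $T'$.
\end{enumerate}
\end{lemma}
\begin{proof}
Color $X$ red and $V-X$ blue, and write $S^+=S\cap X$ and $S^-=S-X$. A set is \emph{mixed} if it has elements of both colors, and \emph{pure} otherwise. Let $M$ consist of a basis of~$X$, a basis of $V-X$, and a deepest leaf of $T$.

If $S\cap M=\emptyset$, then the columns of $A[S^+,S^-]$ are spanned by the columns indexed by $M^-\subseteq V-S$, and so $\rho(S^+)=\rank A[S^+,V-S]$. The same holds for $S^-$. Thus
\begin{equation}\label{eq:unzip}
\rho(S^+)\le\rho(S)\quad\text{and}\quad\rho(S^-)\le\rho(S)\qquad\text{if }S\cap M=\emptyset.
\end{equation}
For a mixed cluster $Z$ disjoint from $M$, the nonempty sets $S^+$, where $S\subseteq Z$ is a cluster, form a binary tree on $Z^+$. Likewise we get a binary tree on $Z^-$. We call these the two \emph{halves} of $Z$. Their clusters have cut-rank at most $k$ by \eqref{eq:unzip}. A pure piece $S-S'$ with $S\subseteq Z$ equals $S^+-S'^+$ or $S^--S'^-$, and so it is a piece of one of the halves.

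Let $\pi(S)=\rho(S^+)+\rho(S^-)-\rho(S)$. If $S'$ is obtained from $S$ by adding red elements, then \eqref{eq:sub} applied to $S'^+$ and $S$ gives $\pi(S)\le\pi(S')$. The same holds for blue elements. Hence $\pi$ is monotone, and its values lie between $\pi(\emptyset)=0$ and $\pi(V)\le2\theta$.

Classify the clusters $S$ that meet $M$ according to $S\cap M$, the value $\pi(S)$, and whether $S$ is mixed. By monotonicity, each class is a path $S_0\subset S_1\subset\cdots\subset S_h$ of $T$, which we call a \emph{stretch}. There are at most $2\abs M-1\le4\theta+1$ possible sets $S\cap M$, and each gives at most $2\theta+2$ stretches. The sets $S_i-S_{i-1}$ are clusters disjoint from $M$, called the \emph{branches} of the stretch. Since $\pi(S_0)=\pi(S_h)$, we have
\begin{equation}\label{eq:additive}
\rho(S)=\rho(S^+)+\rho(S^-)-\pi(S_0)\qquad\text{for every set $S$ with }S_0\subseteq S\subseteq S_h.
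\end{equation}
If the bottom cluster $S_0$ has a child disjoint from $M$, then we call this child \emph{exceptional}. The branches, the exceptional clusters, and the singletons of $M$ partition $V$. Each stretch accounts, at its bottom, for at most one exceptional cluster or singleton of $M$.

We modify the tree in three steps. Each modification keeps the width at most $k$, keeps every pure piece a piece, and leaves the end clusters of all stretches unchanged. If $S_0$ is pure, then so is $S_h-S_0$, which is a single piece or is empty. We apply the first two steps to each stretch in which $S_0$ is mixed.

\smallskip\noindent\emph{Step 1: making the branches pure.}
Let $Z$ be a mixed branch, lying between the clusters $S$ and $S\cup Z$ of the path. By \eqref{eq:additive},
\[ \rho(S\cup Z^+)+\rho(S\cup Z^-)=\rho(S)+\rho(S\cup Z)\le2k. \]
So we can replace $Z$ by its two halves, attached to the path one after the other in a suitable order, and keep the width at most $k$. Only clusters inside $Z$ are lost. Consider a pure piece $Y-Y'$. If $Y\subseteq Z$, then it is a piece of a half. The case $\emptyset\ne Y'\subseteq Z\subsetneq Y$ cannot occur, as the piece would contain $S_0$. In all other cases $Y$ and $Y'$ are unaffected.

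\smallskip\noindent\emph{Step 2: gathering the branches.}
Now all branches are pure. A \emph{block} is a maximal run of consecutive branches of one color. Let $B_1,B_2,\ldots$ be the blue blocks from bottom to top, and let $Q_x$ be the red block between $B_x$ and $B_{x+1}$. The clusters $S$ of the path along $B_x$ all have the same red part, and we put $a_x=\rho(S^+)$. Similarly, put $b_x=\rho(S^-)$ for the clusters $S$ along $Q_x$. If $S$ lies along $B_x$ and $S'$ lies along $B_y$, then \eqref{eq:additive} gives
\[ a_x-a_y=\rho(S)-\rho(S'^+\cup S^-)\le k. \]
Thus the numbers $a_x$ take at most $k+1$ values.

Suppose that there are at least $3^{k+1}$ blue blocks. Take $i$ and $j$ from Lemma~\ref{lem:repeat}, and choose $y$ with $i\le y<j$ that minimizes $b_y$. Reorder the blocks from $B_i$ to $B_j$ as
\[ B_i,\ldots,B_y,\quad Q_i,\ldots,Q_{j-1},\quad B_{y+1},\ldots,B_j. \]
Compare the parent cluster of a branch before and after. For a branch in $B_x$, the blue part is unchanged, and the cut-rank of the red part changes from $a_x$ to $a_i=a_j\le a_x$. For a branch in $Q_x$, the red part is unchanged, and the cut-rank of the blue part changes from $b_x$ to $b_y\le b_x$. By \eqref{eq:additive}, the width is still at most $k$.

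The only clusters that can be lost lie on the path strictly between the top of $B_i$ and the bottom of $B_j$. Suppose that $Y-Y'$ is a pure piece and that $Y$ or $Y'$ is such a cluster. The color changes at the top of $B_i$ and at the bottom of $B_j$, and $S_0$ is mixed. Hence both $Y$ and $Y'$ are on the path, and $Y-Y'$ is a run of branches within one block. It remains a piece.

Since $j\ge i+2$, the number of blocks has decreased. We repeat until there are fewer than $3^{k+1}$ blue blocks, and so at most $3^{k+1}$ red blocks. The union of each block is a piece.

\smallskip\noindent\emph{Step 3: exceptional clusters.}
Let $Z$ be exceptional, and let $Z'\subseteq Z$ be a minimal cluster such that $Z-Z'$ is pure. If $Z'$ is mixed, then we replace the two subtrees below $Z'$ by the halves of $Z'$. In either case $Z^+$ is now the disjoint union of at most two pieces. A pure piece $Y-Y'$, say a red one, could be lost only if $\emptyset\ne Y'\subsetneq Z'\subsetneq Y$. In that case $Z-Z'$ is empty or contains the sibling of $Z'$, which is red. So $Z-Y'$ is red, contrary to the minimality of~$Z'$.

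\smallskip
In the resulting tree, each stretch accounts for at most $3^{k+1}+2$ red pieces. This proves (i) and (ii). If $T$ is linear, then every cluster disjoint from $M$ is a singleton, because $M$ contains a deepest leaf. Then Steps 1 and 3 do nothing and Step 2 only permutes leaves, which proves~(iii).
\end{proof}

Without the clause on linear decompositions, the next proposition is the Dealternation Lemma of Korhonen and Soko\l owski~\cite{KS2024}, modeled on that of Boja\'nczyk and Pilipczuk~\cite{BP2022} for tree-width. The passage from a local statement to a global one is taken from these papers. The linear case is close to the typical sequences of~\cite{BK1996,JKO2017}.

\begin{proposition}\label{prop:global}
Let $H$ be a decomposition of width at most $\theta$. If there is a decomposition of width at most $k$, then there is one in which every cluster of $H$ is the disjoint union of at most $p(\theta)$ pieces. The same holds for linear decompositions of width at most $k$.
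\end{proposition}
\begin{proof}
Apply Lemma~\ref{lem:local} to the clusters of $H$ one at a time, children before parents. A cluster treated earlier is contained in the current one or is disjoint from it, and so its pieces survive by~(ii).
\end{proof}

\section{Full sets}\label{sec:full}

Let $H$ be an annotated decomposition of width at most $\theta$, and let $p=p(\theta)$. In this section the hidden factors also depend on $\theta$.

We write a decomposition $T$ as a \emph{word}. A leaf $v$ is written as $v$. An internal node is written as an opening bracket, the words of its two children, and a closing bracket, and these two brackets are called \emph{mates}. If $T$ is linear, then we always write a leaf child second.

A \emph{partial solution} at a cluster $X$ of $H$ is a list of $3p$ possibly empty words, built as follows. If $X=\{v\}$, then it is the word $v$ followed by empty words. If $X$ has children $X_1$ and $X_2$, then we take a partial solution at each child and at most $2p$ new pairs of mates. We concatenate these $6p$ words and the new brackets into $3p$ words, using each exactly once. We call the way of doing so a \emph{pattern}. There are $O(1)$ patterns.

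\begin{lemma}\label{lem:word}
Let $T$ be a decomposition in which every cluster of $H$ is the disjoint union of at most $p$ pieces. Then the word of $T$, followed by empty words, is a partial solution at the root of $H$.
\end{lemma}
\begin{proof}
The union of two intersecting pieces $S_1-S_1'$ and $S_2-S_2'$ is a piece. To see this, assume that $S_2\subseteq S_1$. As $S_2\not\subseteq S_1'$, either $S_1'\cap S_2=\emptyset$ and the union is $S_1-S_1'$, or $S_1'\subseteq S_2$ and the union is $S_1-(S_1'\cap S_2')$. So the maximal pieces inside a cluster $X$ of $H$ partition $X$, and there are at most $p$ of them.

The \emph{letters} of a piece $F$ are its elements and the brackets of those nodes of $T$ whose two children both meet $F$. There are $\abs F-1$ such nodes, and each has a child contained in~$F$. Hence disjoint pieces have disjoint sets of letters. If $F$ is a cluster, then its letters form one interval of the word of $T$. Otherwise let $F=S-S'$ and let $S''$ be the parent of $S'$. The letters of $F$ are those in the word of $S$ but not in the word of $S''$, together with those in the word of $S''-S'$. They form at most three intervals.

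Let the letters of a cluster $X$ of $H$ be those of its maximal pieces. They form at most $3p$ maximal intervals and include between $\abs X-p$ and $\abs X-1$ pairs of mates. If $X$ has children $X_1$ and $X_2$, then their sets of letters are disjoint and are contained in that of $X$, which has at most $2p$ further pairs. By induction, the maximal intervals for $X$, padded with empty words, form a partial solution at $X$.
\end{proof}

\begin{proposition}\label{prop:exact}
Given $H$, we can in time $O(n)$ find a decomposition of width at most $k$ or conclude that there is none. The same holds for linear decompositions.
\end{proposition}
\begin{proof}
We regard a partial solution at $X$ as a relational structure on its letters. Unary relations tell whether a letter is an element, an opening bracket, or a closing bracket, which word it is in, and, for an element $v$, its label $c_X(v)$. Binary relations give the order within each word, the mates, and the value of $A_{uv}$ for distinct elements $u$ and $v$.

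Call an interval an \emph{item} if it is a single element or runs from an opening bracket to its mate. There is a first-order sentence $\psi$ stating the following.
\begin{itemize}
\item All letters are in the first word, and this word is an item.
\item The interior of every bracketed item is the concatenation of two items. In the linear case, the second of them is a single element.
\item No item has $k+1$ elements inside it and $k+1$ elements outside it that index a nonsingular submatrix of $A$.
\end{itemize}
A partial solution at the root that satisfies $\psi$ is the word of a decomposition of the required kind. Conversely, if such a decomposition exists, then some partial solution at the root satisfies $\psi$, by Proposition~\ref{prop:global} and Lemma~\ref{lem:word}.

Two structures have the same \emph{type} if they satisfy the same first-order sentences of quantifier rank at most that of $\psi$. There are $O(1)$ types. The \emph{full set} of $X$ is the set of types of partial solutions at $X$.

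By \eqref{eq:label} and the rule for updating labels, a partial solution at $X$ arises from the disjoint union of the two partial solutions at its children and the new brackets, each marked with its origin, by a quantifier-free redefinition of the relations. The redefinition depends only on the pattern and the two matrices stored at $X$. Disjoint unions and quantifier-free redefinitions respect types, by the Feferman--Vaught theorem; see~\cite{Makowsky2004}. So the resulting type is determined by the two given types, the pattern, and the two matrices. The table of this dependence can be computed from $k$, $\F$, and $\theta$ alone: start with the one-element structures, apply all the finitely many operations, and keep one structure of each type until no new type appears.

We now compute all full sets from the leaves up, in time $O(1)$ per node. For each type in a full set we record a pattern and two types that produce it. If a type at the root satisfies~$\psi$, then we follow these records and build a corresponding partial solution. With words stored as linked lists, this also takes time $O(1)$ per node. Finally we parse the word into a tree.
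\end{proof}

\section{Finding many small cuts}\label{sec:many}

A \emph{group} is a set of parts of a partition. Its cut-rank is the cut-rank of its union. We first show that there are many small groups of small cut-rank.

\begin{lemma}\label{lem:groups}
Suppose that $\rho$ has branch-width at most $k$. Let $L\ge2$, and let $\PP$ be a titanic partition with $N\ge2L$ parts. Then there are at least $N/(8L)$ disjoint groups, each having between $L$ and $2L$ parts and cut-rank at most $6k$.
\end{lemma}
\begin{proof}
Take the tree from Lemma~\ref{lem:tree} and root it at a new node subdividing an edge. While at least $L$ parts remain, detach the subtree at a lowest node that has at least $L$ remaining parts below it. Each detached subtree carries between $L$ and $2L$ parts. So their number $g$ is at least $(N-L)/(2L)\ge N/(4L)$. At most $g$ edges were cut, and therefore at most $g/2$ of these subtrees are incident with four or more cut edges. For each other subtree, the union of its parts is an intersection of at most three sets of cut-rank at most $2k$. It has cut-rank at most $6k$ by \eqref{eq:sub}.
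\end{proof}

The algorithm does not know the tree in this proof. The next lemma, which holds for all matrices, will make the groups visible.

\begin{lemma}\label{lem:greedy}
Let $t\ge1$ be an integer and let $A'$ be a $U\times R$ matrix over $\F$ with $z$ nonzero entries. In time $O(\abs U+\abs R+z)$ we can find
\begin{enumerate}[(i)]
\item a set $W\subseteq R$ with $\abs W\le2\abs U/t$,
\item the partition of $U$ into \emph{classes} of rows that agree on $W$, and
\item a $U\times R$ matrix $E$ with at most $qt^2$ nonzero entries in each column, such that rows of $A'-E$ in the same class are equal.
\end{enumerate}
\end{lemma}
\begin{proof}
The \emph{error} of a column on a class is the least number of entries that must be changed to make the column constant on that class. The error of a column is the sum of its errors on all classes. It does not increase when the classes are refined.

Start with $W=\emptyset$ and a single class, and scan the columns once. If the current column has error more than $qt^2$, then add it to $W$ and refine the classes accordingly. At the end every column has error at most $qt^2$. We obtain $E$ by subtracting from each column, on each final class, a most frequent value.

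We bound $\abs W$. Since there are never more than $\abs U$ classes, at most $\abs U/t$ columns of $W$ split $t$ or more classes when they were added. Every other column of $W$ had error more than $qt$ on some class, and so it split this class into subclasses of which at least two have size at least $t$. The classes of size at least $t$ that occur during the scan form a tree under inclusion, with at most $\abs U/t$ leaves. It has at most $\abs U/t$ nodes with two or more children. This proves~(i).

For the running time, we keep the classes as doubly linked lists together with their sizes, as usual in partition refinement~\cite{PT1987}. We can then compute the error of a column, and refine by it, by visiting only its nonzero entries. To compute a column of $E$, we run through a whole class only if $0$ is not a most frequent value on it. In that case at least half of the entries on that class are nonzero, and they pay for the work.
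\end{proof}

We fix the constants
\[ s=q^{6k},\qquad r=6k+2s,\qquad \ell=3^r+1,\qquad L=\ell\,(r+2^s\ell^2),\qquad \delta=\frac1{48L}. \]
A partition is stored by listing a basis of each part. We write $R$ for the union of these bases. An array indexed by $V$ tells whether an element is in $R$ and, if so, in which part it lies.

\begin{proposition}\label{prop:find}
Let $\PP$ be a titanic partition with $N\ge48L$ parts, each of cut-rank at most $2k$. Suppose that at most $\delta N$ parts are designated as \emph{long}, the others being \emph{short}, and that $d(v)\le D$ for every $v\in R$ in a short part. In time $O(N(D+1))$ we can either conclude that $\rho$ has branch-width more than $k$, or find at least $N/(32L^2)$ disjoint groups of short parts, each having between $\ell$ and $2L$ parts and cut-rank at most $r$.
\end{proposition}
\begin{proof}
Let $U$ be the set of elements of $R$ in short parts, so that $\abs U\le\abs R\le2kN$. We extract $A'=A[U,R]$ from the lists of the elements of $U$ and apply Lemma~\ref{lem:greedy} with $t=4k/\delta$. This takes time $O(N(D+1))$, and gives $\abs W\le\delta N$. Everything that follows takes time $O(N)$.

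For a group $\mathcal S$ of short parts with union $S$, let $K(\mathcal S)$ be the set of classes meeting $R\cap S$, and let
\[ \eta(\mathcal S)=\rank E[R\cap S,R-S]. \]
The matrix $A'-E$ has at most $\abs{K(\mathcal S)}$ distinct rows in $R\cap S$. So Lemma~\ref{lem:basis} gives
\begin{equation}\label{eq:compare}
\abs{\rho(S)-\eta(\mathcal S)}\le\abs{K(\mathcal S)}.
\end{equation}

Define a simple graph $\Gamma$ on $\PP$ as follows. For each $w\in R$, we make a clique of the part containing $w$ and all parts containing some $u$ with $E_{uw}\ne0$. The degrees in $\Gamma$ sum to at most $2kN(qt^2+1)^2$. Hence at most $\delta N$ parts have degree more than $\Delta=2k(qt^2+1)^2/\delta$.

A \emph{candidate} is a nonempty group $\mathcal S$ of at most $2L$ short parts, each of degree at most $\Delta$, such that $\Gamma[\mathcal S]$ is connected and $\abs{K(\mathcal S)}\le s$. Each part is in $O(1)$ candidates, and the rows of a candidate have $O(1)$ nonzero entries in $E$. So we can list all candidates together with their values of $K$ and $\eta$. We select disjoint groups in two passes.

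In the first pass, we scan the candidates that have at least $\ell$ parts and satisfy $\eta\le6k+s$. We select each one that is disjoint from those selected before. By \eqref{eq:compare}, it has cut-rank at most~$r$.

In the second pass, we take the candidates that have fewer than $\ell$ parts and satisfy $\eta=0$. We sort them into \emph{buckets} with equal $K$ by radix sort. We scan each bucket while keeping a \emph{pile} of candidates, which is empty at first. A candidate is put on the pile if it is disjoint from all selected groups and from all candidates on the pile. Whenever the pile has $\ell$ candidates, we select their union and start a new pile. At the end of the bucket, we discard the unfinished pile. A group selected in this pass has between $\ell$ and $\ell^2\le2L$ parts. It satisfies $\eta=0$ and $\abs K\le s$, and so its cut-rank is at most $s$.

It remains to show that enough groups are selected if the branch-width is at most $k$. Take the groups of Lemma~\ref{lem:groups}. Call one of them \emph{clean} if none of its parts is long, meets $W$, or has degree more than $\Delta$. The number of clean groups is at least
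\[ \frac N{8L}-3\delta N=\frac N{16L}. \]
We claim that every clean group shares a part with a selected group.

Suppose that a clean group $\mathcal X$, with union $X$, does not. The matrix $A[R\cap X,R-X]$ has rank at most $6k$, and so it has at most $s$ distinct rows. Since $W\subseteq R-X$, we get $\abs{K(\mathcal X)}\le s$. Then $\eta(\mathcal X)\le6k+s$ by \eqref{eq:compare}. Let $\mathcal S_1,\ldots,\mathcal S_h$ be the components of $\Gamma[\mathcal X]$. All of them are candidates. By the definition of $\Gamma$, no row of one component has a nonzero entry of $E$ in a column of another, and no column of $E$ has nonzero entries in the rows of two components. Therefore
\[ \eta(\mathcal S_1)+\cdots+\eta(\mathcal S_h)=\eta(\mathcal X)\le6k+s. \]

Every component has fewer than $\ell$ parts, since otherwise it would have been selected in the first pass. So $h\ge L/\ell=r+2^s\ell^2$, and at least $2^s\ell^2$ components have $\eta=0$. Their sets $K$ are subsets of $K(\mathcal X)$, and hence $\ell^2$ of them lie in one bucket. When such a component was scanned, it was put on the current pile or already met it. That pile was never selected, by our assumption on $\mathcal X$, and so it is the unfinished pile of the bucket. But the unfinished pile has fewer than $\ell^2$ parts and cannot meet $\ell^2$ disjoint groups. This proves the claim.

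A selected group meets at most $2L$ clean groups. So at least $N/(32L^2)$ groups are selected. If we obtain fewer, then we conclude that the branch-width is more than $k$.
\end{proof}

\section{The proof}\label{sec:proof}

We now build the approximate decomposition that Proposition~\ref{prop:exact} requires.

\begin{proposition}\label{prop:approx}
In time $O(n+m)$ we can either conclude that $\rho$ has branch-width more than $k$, or find an annotated decomposition of width at most $96kL$.
\end{proposition}
\begin{proof}
By bucket sort, order $V$ as $v_1,\ldots,v_n$ so that $d(v_1)\ge\cdots\ge d(v_n)$. For $1\le j\le n$, let
\[ \phi(j)=1+d(v_{\lfloor\delta j\rfloor+1}). \]
This function is non-increasing. Each index $\lfloor\delta j\rfloor+1$ arises from at most $48L$ values of $j$, and so
\begin{equation}\label{eq:sum}
\sum_{j=1}^n\phi(j)\le n+48Lm.
\end{equation}

We maintain a titanic partition $\PP$ whose parts have cut-rank at most $2k$. For each part we keep a binary tree on its elements, annotated with respect to the whole matrix $A$, and the basis of the part is the one at the root of its tree. We start with the partition into singletons. Auxiliary arrays indexed by $V$ are allocated once, and only the entries that were used are cleared afterwards.

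As long as the number $N$ of parts is at least $48L$, we perform the following \emph{round}.
\begin{enumerate}[(1)]
\item Designate a part as long if its basis contains some $v_i$ with $i\le\delta N$. Apply Proposition~\ref{prop:find} with $D=\phi(N)-1$, and stop if it concludes that the branch-width is more than $k$.
\item By Lemma~\ref{lem:split}, partition the union of each group found into at most $3^r=\ell-1$ titanic sets, each a union of parts. These sets replace the parts of the group. If one of them has cut-rank more than $2k$, then stop; the branch-width is more than $k$ by Lemma~\ref{lem:tree}.
\item For each new part, join the trees of the old parts inside it, one after another in any order, and annotate the new nodes. Then update $R$.
\end{enumerate}

By Lemma~\ref{lem:basis}, all cut-ranks, bases, and stored matrices needed for one group in (2) and~(3) can be computed from the rows of $A[R,R]$ that belong to the group. There are $O(1)$ such rows, each with at most $D$ nonzero entries, and so this takes time $O(D+1)$. Hence the whole round takes time $O(N\phi(N))$.

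Each group loses at least one part. So a completed round leaves $N'$ parts, where $N-N'\ge N/(32L^2)$. As $\phi$ is non-increasing,
\[ N\phi(N)\le32L^2(N-N')\,\phi(N)\le32L^2\sum_{j=N'+1}^N\phi(j). \]
The ranges of summation for different rounds are disjoint. By \eqref{eq:sum}, all completed rounds together take time $O(n+m)$. The same bound holds for a round in which we stop, because $N\phi(N)\le\sum_{j\le N}\phi(j)$.

When fewer than $48L$ parts remain, we join their trees in any order. Annotating the new nodes involves $O(1)$ rows and takes time $O(n)$. Every cluster of the final tree was, when it was created, a union of at most $48L$ parts of cut-rank at most $2k$. By \eqref{eq:sub}, the width is at most $96kL$.
\end{proof}

Propositions~\ref{prop:approx} and~\ref{prop:exact}, with $\theta=96kL$, give the following theorem.

\begin{theorem}\label{thm:matrix}
Given the $m$ nonzero entries of a symmetric $n\times n$ matrix over $\F$, one can in time $O_{k,\F}(n+m)$ find a decomposition of width at most $k$ or correctly report that there is none. The same holds for linear decompositions.\qed
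\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Width $0$ is possible exactly when the graph has no edges, and so we may assume that $k\ge1$ and $n\ge2$. Apply Theorem~\ref{thm:matrix} to the adjacency matrix over the binary field, which has two nonzero entries for each edge. All constants and tables are computable from $k$, and so one algorithm serves for all $k$.
\end{proof}

\section{Clique-width, vertex-minors, and matroids}\label{sec:more}

\subsection{Clique-width}

A \emph{clique-width expression} builds a graph from labeled single vertices by taking disjoint unions, adding all edges between two distinct labels, and renaming labels. The \emph{clique-width} is the least number of labels needed. Given an expression with a bounded number of labels, a fixed counting monadic second-order sentence on vertices and vertex sets can be evaluated in time linear in the length of the expression~\cite{CMR2000,CE2012}.

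\begin{proof}[Proof of Corollary~\ref{cor:mso}]
Rank-width is at most clique-width~\cite{OS2006}. So Proposition~\ref{prop:approx} returns an annotated decomposition of width at most $\theta=96kL$. We convert it into an expression whose labels are pairs $(i,c)$, where $i\in\{0,1,2\}$ and $c$ is a binary vector of length at most $\theta$. The expression for a cluster $X$ will give each $v\in X$ the label $(0,c_X(v))$. To obtain it, rename each label $(0,c)$ to $(i,c)$ in the expression for the child $X_i$, take the disjoint union, add the edges prescribed by \eqref{eq:label}, and rename according to the second matrix stored at $X$. This uses $O(1)$ operations per node, and so the expression has length $O(n)$.
\end{proof}

\subsection{Vertex-minors}

\begin{corollary}
Let $\mathcal C$ be a class of graphs that is closed under isomorphism and vertex-minors and omits some circle graph. Then there exists a linear-time algorithm for testing membership in~$\mathcal C$.
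\end{corollary}
\begin{proof}
By the grid theorem of Geelen, Kwon, McCarty, and Wollan~\cite{GKMW2023}, the graphs in $\mathcal C$ have rank-width at most some $k$. Graphs of rank-width at most $k$ are well-quasi-ordered by vertex-minors~\cite{Oum2008b}. So such a graph is in $\mathcal C$ if and only if it has no vertex-minor in a certain finite list. This condition is expressible in counting monadic second-order logic~\cite{CO2007}. We test the rank-width by Theorem~\ref{thm:main}, and then evaluate the sentence as in the previous proof.
\end{proof}

\subsection{Matroids}

Branch-decompositions and path-decompositions of a matroid $M$ on $V$ are decompositions and linear layouts of $V$, with width measured by
\[ \lambda_M(X)=r_M(X)+r_M(V-X)-r_M(V). \]
A \emph{standard representation} of $M$ is a representation $(I\mid C)$, where $I$ is an identity matrix.

\begin{proof}[Proof of Theorem~\ref{thm:matroid}]
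Index the rows of $C$ by the base $B$ that corresponds to $I$, and its columns by $V-B$. Then $r_M(X)=\abs{X\cap B}+\rank C[B-X,X-B]$, and therefore
\[ \lambda_M(X)=\rank C[B-X,X-B]+\rank C[B\cap X,V-(B\cup X)]. \]
This is the cut-rank of $X$ for the symmetric matrix
\[ A=\begin{pmatrix}0&C\\C^{\mathsf T}&0\end{pmatrix}, \]
which has at most $2m$ nonzero entries. Width $0$ is possible exactly when $C=0$, and the remaining cases follow from Theorem~\ref{thm:matrix}.
\end{proof}

\end{document}
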